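# The spherical maximal theorem and the pointwise ergodic theorem for spheres on semisimple Lie groups of any rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a semisimple Lie group whose symmetric space $X$ has dimension $n$. We prove that averages over geodesic spheres satisfy the maximal inequality on $L^p(X)$ in the sharp range $p>n/(n-1)$. In the same range, they satisfy the maximal inequality and the pointwise ergodic theorem in every probability-preserving action of $G$. The theorem on $X$ was known in rank one, and the ergodic theorem in rank one with $n\ge3$. We settle all remaining cases, including circle averages for $\mathrm{SL}_2(\mathbb R)$, and obtain the Lorentz endpoint for $n\ge3$.

## 1. Introduction

Let $G$ be a connected semisimple Lie group with finite centre and no compact factors, and let $K$ be a maximal compact subgroup. Give $X=G/K$ the metric induced by a positive multiple of the Killing form. Put
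$$o=eK,\qquad n=\dim X,\qquad p_n=\frac n{n-1}.$$
Let $\sigma_t$ be the bi-$K$-invariant probability measure on $G$ that projects to normalized Riemannian area on the sphere of radius $t$ about $o$. For a measure-preserving Borel right action of $G$ on a standard $\sigma$-finite space $(Z,\mu)$, set
$$S_tf(z)=\int_G f(zg)\,d\sigma_t(g),\qquad S^*f=\sup_{t>0}S_t|f|.$$
When $Z=G$ and $f$ is a function on $X$, $S_tf(x)$ is the mean of $f$ over the sphere of radius $t$ about $x$.

The problem is to determine when $S^*$ is bounded on $L^p$, and when $S_tf$ converges almost everywhere as $t\to\infty$.

### Previous results

On $\mathbb R^n$ the range is $p>p_n$, by Stein [St] and Bourgain [B2], with restricted weak type at $p_n$ for $n\ge3$ [B1]. The corresponding ergodic theorems are due to Jones [J] and Lacey [L]. For semisimple groups, the following is known; see also the survey [N2].

- **Rank one, on $X$.** The maximal theorem for $p>p_n$ is due to El Kohen [E] for real hyperbolic spaces with $n\ge3$, to Nevo and Stein [NS] for all $n\ge3$, and to Ionescu [I] for $n=2$. Ionescu also found the sharp exponential decay in the radius. Dakshi and Pusti [DP] recently treated means of complex order, again in rank one.
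- **Rank one, actions.** Nevo [N1] and Nevo and Stein [NS] proved the maximal and pointwise ergodic theorems for $p>p_n$, provided $n\ge3$.
- **Higher rank.** Margulis, Nevo and Stein [MNS] treated balls. Spheres of bounded radius fall under the local theory of Sogge and Stein [SS]. Spheres of integer radius can be handled when there is a spectral gap; see Hong and Ray [HR]. For complex $G$, Cowling and Nevo [CN] treated a different singular family, the double cosets $K\exp(tH)K$ in a fixed regular direction $H$.

To my knowledge, the problem was open in every rank at least two, even on $X$, and for actions of $\mathrm{SL}_2(\mathbb R)$.

### New results

Let $\rho$ be the half-sum of the positive restricted roots, counted with multiplicity. Note that $n\ge3$ is automatic in higher rank.

**Theorem A.** *Let $X$ have any rank, with $n\ge3$. Then $S^*$ is bounded on $L^p(X)$ for $p_n<p\le\infty$, and from $L^{p_n,1}(X)$ to $L^{p_n,\infty}(X)$. For $p_n<p<\infty$ and integers $k\ge1$,*
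$$\Big\|\sup_{k\le t\le k+1}S_t|f|\Big\|_p\le Ck^{C}\exp\Big(-\frac{2|\rho|k}{\max(p,p')}\Big)\|f\|_p .\tag{1}$$

**Theorem B.** *Let $G$ have any rank, with $n\ge2$. Suppose $\mu(Z)=1$, and let $\Pi$ be the conditional expectation onto the $G$-invariant functions.*

1. *$S^*$ is bounded on $L^p(Z)$ for $p_n<p\le\infty$. If $n\ge3$, it is also bounded from $L^{p_n,1}(Z)$ to $L^{p_n,\infty}(Z)$.*
2. *If $f\in L^p(Z)$ with $p>p_n$, or if $n\ge3$ and $f\in L^{p_n,1}(Z)$, then $S_tf\to\Pi f$ almost everywhere as $t\to\infty$.*
3. *Suppose the action has a spectral gap, that is, $(I-\Pi)L^2(Z)$ has no almost invariant vectors. For each $p_n<p<\infty$ there is $\theta>0$ such that*
$$\Big\|\sup_{t\ge1}e^{\theta t}|S_tf-\Pi f|\Big\|_p\le C\|f\|_p .$$

Parts 1 and 2 require neither a spectral gap nor irreducibility. Section 7 shows that the range $p>p_n$, the Lorentz index $1$, and the exponential rate in (1) are optimal. No claim is made about $L^{2,1}$ when $n=2$.

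### Method

The starting point is the key idea of Wang, Yan and Zhang [WYZ], which they trace to Peral and Tao. After normalization by the square root of the volume density, a spherical mean and its radial derivative combine into a pure wave, up to an error one order lower. They use this to deduce wave estimates from spherical means, and obtain it from the Harish-Chandra expansion in one radial variable.

We use it in the opposite direction. In higher rank, spheres are not homogeneous and that expansion does not apply to their means. We therefore allow an arbitrary angular amplitude in the mean. The error is then exactly another such mean (identity (6) below), so the relation can be iterated. This gives the full Euclidean decay in frequency together with exponential decay in the radius, uniformly over the spherical unitary dual away from the trivial representation.

The maximal estimates then use Bourgain's splitting argument [B1] and summation over unit intervals of radii, as in [MNS, I]. Actions without a spectral gap are handled by a frequency cutoff that grows exponentially with the radius.

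## 2. Preliminaries

Constants $C,c>0$ may change from line to line. They never depend on radii, frequencies or functions.

### Geometry

Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$, identify $\mathfrak p$ with $\mathbb R^n$, and put $\operatorname{Exp}Y=\exp(Y)o$. Let $\mathbb S\subset\mathfrak p$ be the unit sphere, with normalized measure $d\omega$. Let $Y^+$ be the $K$-conjugate of $Y$ in the closed positive chamber. The function
$$\rho(Y^+)=\max_{h\in K}\langle\operatorname{Ad}(h)Y,\rho\rangle$$
is Lipschitz and positively homogeneous, and $c_0|Y|\le\rho(Y^+)\le|\rho||Y|$ for some $c_0>0$.

The Jacobian of $\operatorname{Exp}$ is
$$J(Y)=\prod_{\alpha>0}\Big(\frac{\sinh\alpha(Y^+)}{\alpha(Y^+)}\Big)^{m_\alpha}.$$
Normalized area on the sphere of radius $t$ is thus $w_t(\omega)\,d\omega$, where
$$w_t(\omega)=J(t\omega)\Big/\int_{\mathbb S} J(t\omega')\,d\omega'.$$
We have
$$c(1+|Y|)^{-n}e^{2\rho(Y^+)}\le J(Y)\le e^{2\rho(Y^+)},\qquad \int_{\mathbb S}J(t\omega)\,d\omega\ge c(1+t)^{-2n}e^{2|\rho|t}.\tag{2}$$
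For the last bound, integrate over the cap of radius $(1+t)^{-1}$ about $\rho/|\rho|$.

Let $B_t$ be the ball of radius $t$ about $o$, let $V(t)$ be its volume, and let
$$Q_t=\frac1{V(t)}\int_0^tV'(s)S_s\,ds$$
be the ball average. If $\ell$ is the rank, then
$$\partial_t\log\big(t^{n-1}J(t\omega)\big)=\frac{\ell-1}t+\sum_{\alpha>0}m_\alpha\,\alpha(\omega^+)\coth\big(t\alpha(\omega^+)\big).$$
This is at least $2c_0$ for all $t>0$, and is bounded for $t\ge1$. Hence $V'$ is increasing and
$$V(t+1)\le CV'(t)\qquad(t\ge1).\tag{3}$$

**Lemma 1.** *Every derivative of $\log J$ of order at least one is bounded on $\mathfrak p$. In particular, $|\partial_tw_t|\le Cw_t$.*

*Proof.* The operator $\operatorname{ad}Y$ is symmetric on $\mathfrak g$, and $2\log J(Y)=\operatorname{tr}h(\operatorname{ad}Y)$ with $h(x)=\log(\sinh x/x)$. The derivative in a direction $Y'$ is $\operatorname{tr}(h'(\operatorname{ad}Y)\operatorname{ad}Y')$, which is bounded because $|h'|\le1$. Moreover,
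$$h'(\operatorname{ad}Y)=\sum_{k\ge1}\big[(\operatorname{ad}Y+i\pi k)^{-1}+(\operatorname{ad}Y-i\pi k)^{-1}\big].$$
Each resolvent has norm at most $(\pi k)^{-1}$. Its $Y$-derivatives of order $m\ge1$ are therefore $O(k^{-m-1})$ uniformly in $Y$, and these bounds are summable. ∎

### Spherical functions

Standard references are [GV, H]. Let $\mathcal P$ be the set of positive-definite spherical functions. For $\varphi\in\mathcal P$, write
$$-\Delta_X\varphi=\tau^2\varphi,\qquad \tau\ge0,\qquad \Lambda=(1+\tau^2)^{1/2}.$$
We have $\varphi(g)=\langle\pi(g)v,v\rangle$, with $\pi$ unitary and $v$ a smooth $K$-fixed unit vector. For an orthonormal basis $(e_j)$ of $\mathfrak p$, $\sum_j\|d\pi(e_j)v\|^2=\tau^2$. Consequently
$$|\varphi|\le1,\qquad|\nabla\varphi|\le\tau.\tag{4}$$

On the $K$-invariant functions in $L^2(Z)$ there is a projection-valued measure $E$ on $\mathcal P$ with the following property. The averaging operator $T$ defined by a finite bi-$K$-invariant measure $\nu$ equals $\int\widehat T\,dE$, where $\widehat T(\varphi)=\int\varphi\,d\nu$. The projection $E(\tau=0)$ is the projection onto the $G$-invariant functions.

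**Lemma 2.** *For $\varphi\in\mathcal P$, the function $F(Y)=J(Y)^{1/2}\varphi(\operatorname{Exp}Y)$ satisfies the Euclidean equation*
$$\Delta F+\Lambda^2F=\Omega F\quad\text{on }\mathfrak p,\tag{5}$$
*where $\Omega=1+\frac12\Delta\log J+\frac14|\nabla\log J|^2$ is bounded together with each of its derivatives.*

*Proof.* This conjugation is classical; see [H, Ch. II, §3]. On the open chamber, the radial parts of $\Delta_X$ and $\Delta$ are
$$\Delta_{\mathfrak a}+\sum_{\alpha>0} m_\alpha(\coth\alpha)\,\partial_\alpha\qquad\text{and}\qquad\Delta_{\mathfrak a}+\sum_{\alpha>0} m_\alpha\alpha^{-1}\partial_\alpha.$$
So, on $K$-invariant functions in exponential coordinates, $\Delta_X=\Delta+\nabla\log J\cdot\nabla$. The product rule gives (5) at regular points, and hence everywhere by continuity. The bounds on $\Omega$ follow from Lemma 1. ∎

### Quoted results

**(F1)** [GV] The Harish-Chandra function satisfies $\Xi(\operatorname{Exp}Y)\le C(1+|Y|)^ne^{-\rho(Y^+)}$. On $L^2(X)$, the measure $E$ is carried by functions $\varphi$ with $|\varphi|\le\Xi$.

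**(F2)** If $G$ is simple and $\varepsilon>0$, then $|\varphi(\operatorname{Exp}Y)|\le C_\varepsilon e^{-c_\varepsilon|Y|}$ for all $\varphi\in\mathcal P$ with $\tau\ge\varepsilon$. In rank one, this follows from $\tau^2=\lambda^2+|\rho|^2$ and $|\varphi_\lambda|\le e^{|\operatorname{Im}\lambda||Y|}\Xi$. In higher rank, there is an integer $N=N(G)$ such that $|\varphi|\le\Xi^{1/N}$ for every $\varphi\in\mathcal P\setminus\{1\}$ [C, CHH].

**(F3)** [MNS] In every probability-preserving action, $f\mapsto\sup_{r\ge1}Q_r|f|$ is bounded on $L^q$ for all $q>1$.

Two more results are used only when $n=2$.

**(F4)** [I] The circular maximal operator on the hyperbolic plane is bounded on $L^p$ for $p>2$.

**(F5)** [MSS] Let $A_r$ be the Euclidean circular mean of radius $r$. Let $g=\sum_{j\ge0}g_j$ be a smooth inhomogeneous Littlewood–Paley decomposition on $\mathbb R^2$. For $2<p<\infty$ there is $\gamma\in(0,1)$ such that, for compact $I\subset(0,\infty)$ and $|\beta|\le2$,
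$$\|\partial_{\zeta,r}^\beta A_rg_j(\zeta)\|_{L^p(\mathbb R^2\times I)}\le C_I\,2^{j(|\beta|-1/p-\gamma)}\|g\|_p .$$
This is the local smoothing theorem, written for circular means.

## 3. Spherical means as waves

For $a\in C^\infty(\mathbb S)$, put $|a|_m(\omega)=\sum_{j\le m}|\nabla^ja(\omega)|$. For a smooth solution $F$ of (5) with $\Lambda\ge1$, define
$$u_a(t)=(t\Lambda)^{\frac{n-1}2}\int_{\mathbb S}a(\omega)F(t\omega)\,d\omega,\qquad \mathcal E_a(t)=|u_a(t)|+\Lambda^{-1}|u_a'(t)|.$$
Let $F^*(t,\omega)$ be the supremum of $|F|$ over the points within distance $1$ of the segment from $0$ to $t\omega$. It is nondecreasing in $t$.

**Lemma 3.** *For all $a\in C^\infty(\mathbb S)$ and $t\ge1/\Lambda$,*
$$\mathcal E_a(t)\le C(1+t)^{n(n+1)}\int_{\mathbb S}|a|_{2n}(\omega)\,F^*(t,\omega)\,d\omega .$$

*Proof.* Write (5) in polar coordinates and integrate by parts on $\mathbb S$. This gives $u_a''(t)+\Lambda^2u_a(t)=u_{\mathcal B_ta}(t)$, where
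$$(\mathcal B_ta)(\omega)=\Omega(t\omega)a(\omega)+t^{-2}\Big(\frac{(n-1)(n-3)}4-\Delta_{\mathbb S}\Big)a(\omega).$$
Equivalently,
$$\frac d{dt}\Big[e^{\mp i\Lambda t}\Big(u_a(t)\mp\frac i\Lambda u_a'(t)\Big)\Big]=\mp\frac i\Lambda\,e^{\mp i\Lambda t}\,u_{\mathcal B_ta}(t).\tag{6}$$
Integrating, with both signs, gives
$$\mathcal E_a(t)\le C\mathcal E_a(1/\Lambda)+\frac C\Lambda\int_{1/\Lambda}^t|u_{\mathcal B_sa}(s)|\,ds.\tag{7}$$
Since the derivatives of $\Omega$ are bounded, we have pointwise on $\mathbb S$
$$|\mathcal B_sa|_{2m}\le C_m(1+s)^{2m+2}s^{-2}|a|_{2m+2}.\tag{8}$$

We prove by induction on $m=0,\dots,n$ that, for all $a$ and all $t\ge1/\Lambda$,
$$\mathcal E_a(t)\le C(1+t)^{m(m+1)}(t\Lambda)^{(n-m-\frac12)_+}\int_{\mathbb S}|a|_{2m}\,F^*(t,\omega)\,d\omega.\tag{9}$$

The interior gradient estimate for Poisson's equation, on a ball of radius $1/\Lambda$, gives
$$|\nabla F(Y)|\le C\Lambda\sup_{|Y'-Y|\le1}|F(Y')|.$$
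Hence $\mathcal E_a(t)\le C(t\Lambda)^{(n-1)/2}\int|a|F^*(t,\omega)\,d\omega$. This proves (9) for $m=0$, and it bounds the first term of (7) at every step.

Suppose (9) holds for some $m<n$, and put $\beta=n-m-\frac12$. For each fixed $s$, apply (9) at time $s$ to the amplitude $\mathcal B_sa$. By (8), the second term of (7) is at most
$$C(1+t)^{(m+1)(m+2)}\int_1^{t\Lambda}v^{\beta-2}\,dv\ \int_{\mathbb S}|a|_{2m+2}\,F^*(t,\omega)\,d\omega .$$
Since $\beta\ne1$, the $v$-integral is at most $C(t\Lambda)^{(\beta-1)_+}$. This proves (9) for $m+1$. The case $m=n$ is the lemma. ∎

The multiplier of $S_t$ is $\widehat S_t(\varphi)=\int w_t(\omega)\varphi(\operatorname{Exp}t\omega)\,d\omega$. Put
$$N_t(\varphi)=|\widehat S_t(\varphi)|+\Lambda^{-1}|\partial_t\widehat S_t(\varphi)|.$$

**Proposition 4.** *Let $\varphi\in\mathcal P$.*

(a) *$N_t\le C$ for all $t>0$, and $N_t\le C(1+t\Lambda)^{-(n-1)/2}$ for $t\le1$.*

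(b) *If $\tau\ge\varepsilon>0$ and $t\ge1$, then $N_t\le C_\varepsilon e^{-c_\varepsilon t}\Lambda^{-(n-1)/2}$.*

(c) *If $|\varphi|\le\Xi$ and $t\ge1$, then $N_t\le Ct^Ce^{-|\rho|t}\Lambda^{-(n-1)/2}$.*

*Proof.* The bound $N_t\le C$ follows from (4) and Lemma 1. We may now assume $t\Lambda\ge1$.

Take $F$ from Lemma 2 and put $a_t(\omega)=w_t(\omega)J(t\omega)^{-1/2}$. Then
$$\widehat S_t=(t\Lambda)^{-\frac{n-1}2}u_{a_t}(t),\qquad 
\partial_t\widehat S_t=(t\Lambda)^{-\frac{n-1}2}\Big(u_{a_t}'(t)+u_{\partial_ta_t}(t)-\frac{n-1}{2t}u_{a_t}(t)\Big),$$
where the prime is taken with the amplitude fixed. By Lemma 1, $|a_t|_{2n}+|\partial_ta_t|_{2n}\le C(1+t)^{2n}a_t$. Lemma 3 therefore gives
$$N_t\le C(1+t)^C(t\Lambda)^{-\frac{n-1}2}\,\mathcal I_t,\qquad \mathcal I_t=\int_{\mathbb S}w_t(\omega)J(t\omega)^{-1/2}F^*(t,\omega)\,d\omega.\tag{10}$$
For $t\le1$ we have $\mathcal I_t\le C$, which proves (a).

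In case (c), (F1) and (2) give $F^*\le C(1+t)^n$. By Cauchy–Schwarz and (2),
$$\mathcal I_t\le Ct^n\Big(\int_{\mathbb S} J(t\omega)\,d\omega\Big)^{-1/2}\le Ct^{2n}e^{-|\rho|t}.$$

For (b), decompose $X=X_1\times\dots\times X_r$ into irreducible factors. Then $\varphi$ is a product of positive-definite spherical functions of the factors, and $\tau^2=\sum\tau_j^2$. After reordering, $\tau_1\ge\varepsilon/\sqrt r$. Let $Y_1$ be the component of $Y$ tangent to $X_1$. By (F2) and (2),
$$|F(Y)|\le Ce^{\rho(Y^+)-c|Y_1|},$$
where we may take $0<c\le c_0$. The exponent is Lipschitz, positively homogeneous and nonnegative. Hence $F^*(t,\omega)\le Ce^{t\rho(\omega^+)-ct|\omega_1|}$, and by (2),
$$\mathcal I_t\le Ct^{2n}\exp\Big(t\max_{\omega\in\mathbb S}\big[2\rho(\omega^+)-2|\rho|-c|\omega_1|\big]\Big).$$
The maximum is strictly negative. Indeed, $\rho(\omega^+)=|\rho|$ forces $\omega^+=\rho/|\rho|$, and $\rho$ has a nonzero component in every factor. This proves (b). ∎

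## 4. Basic maximal estimates

Averaging $f$ over $K$ does not change $S_tf$, and is bounded on all the spaces considered. So in Sections 4–6 all functions are $K$-invariant. We also use only rational radii, and set
$$M_If=\sup_{t\in I\cap\mathbb Q}|S_tf|,\qquad M_k=M_{[k,k+1]}\quad(k\ge1),\qquad\kappa=\frac{n-2}2 .$$
Section 7 removes the restriction to rational radii.

### Frequency cutoffs

For $0<\delta\le1$ and $l\ge1$, define
$$R_\delta=(I-Q_{\delta/n})^n,\qquad P_\delta=I-R_\delta,\qquad D_0=P_1,\qquad D_l=P_{2^{-l}}-P_{2^{1-l}}.$$
These operators are uniformly bounded on every $L^p$. Expanding the power shows that $|P_\delta f|\le CQ_\delta|f|$.

By (4), $|1-\widehat Q_r|\le r\tau$. Integrating Proposition 4(a) gives $|\widehat Q_r|\le C(r\Lambda)^{-1/2}$ for $r\le1$. Thus
$$|\widehat R_\delta|\le C\min(1,\delta\Lambda)^n,\qquad|\widehat D_l|\le C\min\big\{(2^{-l}\Lambda)^n,(2^{-l}\Lambda)^{-1/2}\big\}\quad(l\ge0).\tag{11}$$

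### Estimates from positivity

Let $t\le s\le t+\delta$. Then $w_t\le Cw_s$ by Lemma 1, and the $\delta$-ball about $\operatorname{Exp}t\omega$ lies in the $2\delta$-ball about $\operatorname{Exp}s\omega$. Therefore
$$|S_tP_\delta f|\le\frac C\delta\int_t^{t+\delta}S_sQ_{2\delta}|f|\,ds.\tag{12}$$
Enlarging the interval of integration to $[k,k+2]$ gives
$$\|M_kP_\delta f\|_1\le C\delta^{-1}\|f\|_1.\tag{13}$$
By (3), $\int_t^{t+1}S_sh\,ds\le CQ_{t+1}h$ for $h\ge0$ and $t\ge1$. So if $\mu(Z)=1$, then (F3) gives
$$\|M_{[1,\infty)}P_\delta f\|_q\le C_q\delta^{-1}\|f\|_q\qquad(q>1).\tag{14}$$

### Estimates in $L^2$

For $j\ge0$, put $f_j=E(2^j\le\Lambda<2^{j+1})f$. The map $t\mapsto S_tf_j$ is $C^1$ with values in $L^2$. Suppose that $N_t\le b$ for $t\in I$ on a set carrying the spectral measure of $f_j$. The inequality
$$\sup_I|u|^2\le|I|^{-1}\int_I|u|^2+2\int_I|u||u'|$$
and the spectral theorem give
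$$\|M_If_j\|_2\le Cb\,(1+2^j|I|)^{1/2}\|f_j\|_2.\tag{15}$$

**Lemma 5.** *Let $\mathcal P'\subset\mathcal P$ be Borel, and suppose $N_t\le b_k\Lambda^{-(n-1)/2}$ on $\mathcal P'$ for $t\in[k,k+1]$. If $f=E(\mathcal P')f$, then*
$$\|M_kD_lf\|_2\le Cb_k2^{-l\kappa}\|f\|_2.\tag{16}$$
*If $n\ge3$, then also*
$$\|M_kf\|_2\le Cb_k\|f\|_2,\qquad\|M_kR_\delta f\|_2\le Cb_k\delta^\kappa\|f\|_2.\tag{17}$$

*Proof.* By (15), $\|M_kf_j\|_2\le Cb_k2^{-j\kappa}\|f_j\|_2$. Apply this to $D_lf$, $f$ and $R_\delta f$, use (11), and sum over $j$. The sums needed are
$$\sum_j2^{-j\kappa}\min\{2^{(j-l)n},2^{(l-j)/2}\}\le C2^{-l\kappa},\qquad\sum_j2^{-j\kappa}\min(1,2^j\delta)^n\le C\delta^\kappa.$$
The first holds for $0\le\kappa<n$, and the second for $0<\kappa<n$. ∎

### Two standard tools

**Lemma 6** (Bourgain's argument [B1]). *Let $n\ge3$. Let $T$ be a countable supremum of absolute values of linear operators, each bounded on all $L^p$, with $\|T\|_{2\to2}\le b$. Suppose that for each $0<\delta\le1$ we have $Tf\le T_\delta'f+T_\delta''f$, where*
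$$\|T_\delta'f\|_{1,\infty}\le a\delta^{-1}\|f\|_1,\qquad\|T_\delta''f\|_2\le b\delta^\kappa\|f\|_2.$$
*Then $\|T\|_{L^{p_n,1}\to L^{p_n,\infty}}\le Ca^{1-2/n}b^{2/n}$.*

*Proof.* For a set $W$ of finite measure and $\lambda>0$,
$$\mu\{T1_W>2\lambda\}\le\big(a\delta^{-1}\lambda^{-1}+b^2\delta^{n-2}\lambda^{-2}\big)\mu(W).$$
This also holds for $\delta>1$, by the $L^2$ bound for $T$. Choosing $\delta^{n-1}=a\lambda/b^2$ proves the estimate on indicators. It extends to $L^{p_n,1}$ because $L^{p_n,\infty}$ is normable. ∎

**Local transference** (Calderón's principle; compare [NS]). Put $f^z(gK)=f(zg)$. Let $T$ be a countable supremum of absolute values of operators given by finite bi-$K$-invariant measures supported in $\{g:d(o,go)\le R\}$. Then $(Tf)^z=T(1_{B_{R+1}}f^z)$ on $B_1$. Also, for $h\ge0$,
$$\int_Z\int_{B_r}h^z\,d\mathrm{vol}\,d\mu(z)=V(r)\int_Zh\,d\mu.$$
So a strong or weak $(p,p)$ bound for $T$, from functions on $B_{R+1}$ to functions on $B_1$, gives the same bound on $Z$. The constant is multiplied by $(V(R+1)/V(1))^{1/p}\le Ce^{CR}$.

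## 5. Small radii, and the proof of Theorem A

**Lemma 7.** *In every action, $M_{(0,1]}$ is bounded on $L^p$ for $p>p_n$. If $n\ge3$, it is bounded from $L^{p_n,1}$ to $L^{p_n,\infty}$.*

*Proof.* For $n=2$, transfer (F4). Let $n\ge3$, and put $I_m=[2^{-m-1},2^{-m}]$ for $m\ge0$. Since $V'(s)\asymp s^{n-1}$ for $s\le4$, (12) gives
$$M_{I_m}P_{2^{-m}\delta}f\le C\delta^{-1}Q_{2^{1-m}}Q_{2^{1-m}\delta}|f|\le C\delta^{-1}Q_{2^{2-m}}|f|.$$
Hence
$$M_{(0,1]}f\le\frac C\delta\sup_{m\ge0}Q_{2^{2-m}}|f|+\Big(\sum_{m\ge0}\big(M_{I_m}R_{2^{-m}\delta}f\big)^2\Big)^{1/2}.\tag{18}$$
The supremum is of weak type $(1,1)$ and bounded on $L^2$, by the Vitali lemma on $X$ and transference.

By Proposition 4(a), (11) and (15),
$$\|M_{I_m}R_{2^{-m}\delta}f\|_2\le C\sum_{j\ge0}d_{j-m}\|f_j\|_2,\qquad d_l=(1+2^l)^{-\kappa}\min(1,2^l\delta)^n.$$
We have $\sum_{l\in\mathbb Z}d_l\le C\delta^\kappa$. By Young's inequality, the last term of (18) has $L^2$ norm at most $C\delta^\kappa\|f\|_2$.

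Taking $\delta=1$ shows that $M_{(0,1]}$ is bounded on $L^2$. Lemma 6 now gives the endpoint, and interpolation with $L^\infty$ gives the rest. ∎

**Proof of Theorem A for rational radii.** By (F1) and Proposition 4(c), Lemma 5 applies to all of $L^2(X)$ with $b_k=Ck^Ce^{-|\rho|k}$. Use the splitting $M_kf\le M_kP_\delta f+M_kR_\delta f$. By (13), (17) and Lemma 6,
$$\|M_k\|_{L^{p_n,1}\to L^{p_n,\infty}}\le Cb_k^{2/n},\qquad\|M_k\|_{2\to2}\le Cb_k,\qquad\|M_k\|_{\infty\to\infty}\le1.$$
Since $p_n'=n$, interpolation gives $\|M_k\|_{p\to p}\le C_pb_k^{2/\max(p,p')}$ for $p_n<p<\infty$. This is (1). Summing over $k$ and adding Lemma 7 proves the other assertions. ∎

## 6. Proof of Theorem B for rational radii

Now $\mu(Z)=1$. Fix $p_n<p<\infty$. For a positive integer $L$ to be chosen, put $\delta_k=2^{-Lk}$ and split
$$M_kf\le M_kR_{\delta_k}f+M_kP_{\delta_k}f.\tag{19}$$
For $f\in L^2$, write $f=f'+f''$, with $f'=E(\tau\ge1)f$ and $f''=E(\tau<1)f$. By Proposition 4, Lemma 5 applies with $b_k=Ce^{-ck}$ on $\{\tau\ge1\}$, and with $b_k=C$ on $\{\tau<1\}$.

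### Step 1. High frequencies

We show that, for suitable $L$,
$$\|M_kR_{\delta_k}\|_{p\to p}\le Ce^{-ck},\tag{20}$$
and that for $n\ge3$ such a bound also holds from $L^{p_n,1}$ to $L^{p_n,\infty}$.

**The case $n\ge3$.** Take $L=1$. By (11), $\|R_{\delta_k}f''\|_2\le C2^{-nk}\|f\|_2$. Applying (17) to $R_{\delta_k}f'$ and $R_{\delta_k}f''$ gives
$$\|M_kR_{\delta_k}f\|_2\le Ce^{-ck}\|f\|_2,\qquad\|M_kR_\delta R_{\delta_k}f\|_2\le Ce^{-ck}\delta^\kappa\|f\|_2.$$
By (13), $\|M_kP_\delta R_{\delta_k}f\|_1\le C\delta^{-1}\|f\|_1$. Lemma 6 gives the endpoint bound, and interpolation with $L^\infty$ gives (20).

**The case $n=2$.** Rescaling the metric only rescales $t$. So let $X$ be the upper half-plane of curvature $-1$, with $o=i$. We claim that, with $\gamma$ as in (F5),
$$\|M_k(I-Q_\delta)f\|_p\le Ce^{Ck}\delta^\gamma\|f\|_p\qquad(0<\delta\le1).\tag{21}$$
Since $R_\delta=(I-Q_{\delta/2})^2$, this implies (20) once $L$ is large.

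By transference and density, it suffices to prove (21) on $X$, with the left-hand norm taken over $B_1$ and with $f\in C_c^\infty(B_{k+4})$.

The hyperbolic circle of radius $t$ about $x+iy$ is the Euclidean circle with centre $x+iy\cosh t$ and radius $y\sinh t$. Its hyperbolic length is $2\pi\sinh t$. Define $g(\zeta)=f(e^k\zeta)/\operatorname{Im}(e^k\zeta)$, extended by zero to $\mathbb R^2$. Then $\|g\|_{L^p(\mathbb R^2)}\le Ce^{Ck}\|f\|_{L^p(X)}$, and
$$S_tf(x+iy)=y\,A_rg(\zeta),\qquad(\zeta,r)=\Phi_k(x,y,t):=e^{-k}\big(x+iy\cosh t,\ y\sinh t\big).$$

On $B_2\times[k,k+1]$, the map $\Phi_k$ is injective and has Jacobian $e^{-3k}y$. Its first and second derivatives are bounded uniformly in $k$, and $r$ stays in a fixed compact subset of $(0,\infty)$. Let $v_j(x+iy,t)=y\,A_rg_j(\zeta)$, with $g_j$ as in (F5), so that $S_tf=\sum_jv_j(\cdot,t)$. For $a,b\in\{0,1\}$, (F5) gives
$$\|\nabla^a\partial_t^bv_j\|_{L^p(B_2\times[k,k+1])}\le Ce^{Ck}2^{j(a+b-1/p-\gamma)}\|f\|_p.$$

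Integration along geodesics and invariance of the Liouville measure give
$$\|(I-Q_\delta)v\|_{L^p(B_1)}\le\min\big\{2\|v\|_{L^p(B_2)},\ \delta\|\nabla v\|_{L^p(B_2)}\big\}.$$
Apply this to $v_j$ and $\partial_tv_j$. Then use $\sup|u|^p\le\int|u|^p+p\int|u|^{p-1}|u'|$ on $[k,k+1]$ to obtain
$$\Big\|\sup_{k\le t\le k+1}|(I-Q_\delta)v_j|\Big\|_{L^p(B_1)}\le Ce^{Ck}2^{-j\gamma}\min(1,2^j\delta)\|f\|_p.$$
Since $Q_\delta$ commutes with $S_t$, summing over $j$ proves (21).

### Step 2. Low frequencies

We show that, for each fixed $L$, the operator
$$\mathcal Lf=\sup_{k\ge1}M_kP_{\delta_k}f$$
is bounded on $L^r$ for $p_n\le r\le\infty$. The case $r=\infty$ is clear, so it suffices to treat $r=p_n$.

First we note that
$$\|M_{[1,\infty)}h\|_2\le C\|h\|_2\qquad\text{if }h=E(\tau<1)h.\tag{22}$$
Indeed, by (11) there is a fixed $\delta$ with $|\widehat P_\delta|\ge\frac12$ on $\{\tau<1\}$. So $h=P_\delta\tilde h$ with $\|\tilde h\|_2\le2\|h\|_2$, and (14) applies.

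Since $P_{\delta_k}=\sum_{l=0}^{Lk}D_l$, we have
$$\mathcal Lf\le\sum_{l\ge0}U_lf,\qquad U_lf=\sup_{k\ge\max(1,\,l/L)}M_kD_lf.$$
By (16),
$$\|U_lf'\|_2\le C2^{-l\kappa}\sum_{k\ge l/L}e^{-ck}\|f\|_2\le C2^{-l\kappa}e^{-cl/L}\|f\|_2.$$
By (22) and (11), $\|U_lf''\|_2\le C\|D_lf''\|_2\le C2^{-ln}\|f\|_2$. Together with (14), this shows that for some $\eta>0$,
$$\|U_l\|_{2\to2}\le C2^{-l(\kappa+\eta)},\qquad\|U_l\|_{q\to q}\le C_q2^l\quad(q>1).$$

If $n=2$, then $p_n=2$ and the first bound is summable. If $n\ge3$, take $1<q<p_n$ and write $1/p_n=(1-\vartheta)/q+\vartheta/2$. Interpolation gives
$$\|U_l\|_{p_n\to p_n}\le C_q2^{l(1-\vartheta(n/2+\eta))}.$$
As $q\downarrow1$, $\vartheta\to2/n$. So the exponent is negative for $q$ close to $1$, and the sum over $l$ converges.

### Step 3. Conclusion

*Part 1.* By (19), $M_{[1,\infty)}f\le\sum_kM_kR_{\delta_k}f+\mathcal Lf$. Steps 1 and 2 and Lemma 7 give the maximal inequalities.

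*Part 2, for bounded $f$.* Subtracting $\Pi f$, assume $\Pi f=0$. By (20), $M_kR_{\delta_k}f\to0$ almost everywhere. For $h=E(\tau\ge\varepsilon)h$, Proposition 4(b) and (16) give
$$\|M_kP_{\delta_k}h\|_2\le C_\varepsilon(Lk+1)e^{-c_\varepsilon k}\|h\|_2,\tag{23}$$
so $M_kP_{\delta_k}h\to0$ almost everywhere. Taking $h=E(\tau\ge\varepsilon)f$, we get
$$\limsup_{k\to\infty}M_kf\le\mathcal L\big(E(0<\tau<\varepsilon)f\big)\quad\text{a.e.}$$
Since $p_n\le2$, Step 2 shows that the $L^2$ norm of the right side tends to $0$ with $\varepsilon$. Thus $M_kf\to0$ almost everywhere. General $f$ are treated in Section 7.

*Part 3.* By (4), a unit vector $h$ in the range of $E(0<\tau<\varepsilon)$ satisfies $\|h(\cdot\,g)-h\|_2^2\le2\varepsilon\,d(o,go)$. A spectral gap therefore forces this projection to vanish for some $\varepsilon>0$.

By (23), $M_kP_{\delta_k}(I-\Pi)$ then has exponentially small norm on $L^2$. By Step 2 it is uniformly bounded on $L^{p_n}$ and $L^\infty$. Interpolation and (20) give
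$$\|M_k(f-\Pi f)\|_p\le Ce^{-ck}\|f\|_p.$$
Multiply by $e^{\theta(k+1)}$ with $0<\theta<c$, and sum over $k$. ∎

## 7. Real radii and sharpness

### Passage to all radii

**Null sets are negligible.** We first show that if $W\subset Z$ is a Borel null set, then $S^*1_W=0$ almost everywhere.

Suppose $Z=G$. For an open set $O\supset W$, the function $t\mapsto S_t1_O(g)$ is lower semicontinuous, so $S^*1_W\le M_{(0,\infty)}1_O$. Let the measure of $O$ tend to zero, and use Section 5, or (F4) if $n=2$.

For general $Z$, the set $W'=\{S^*1_W>0\}$ is analytic, hence measurable. For almost every $z$, the set $\{g:zg\in W\}$ is Haar-null. For such $z$, the previous case shows that $zg\notin W'$ for almost every $g$. Fubini's theorem and the invariance of $\mu$ give $\mu(W')=0$. This also settles $p=\infty$.

**Continuity in the radius.** Let $\mathcal D$ consist of the bounded integrable Borel functions $f$ for which $g\mapsto f(zg)$ is continuous for every $z$. Convolution with $C_c(G)$ shows that $\mathcal D$ is dense in $L^p$ for $p<\infty$, and in $L^{p_n,1}$. For $f\in\mathcal D$, both $S_tf(z)$ and $S_t|f|(z)$ are continuous in $t$.

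Let $f$ be a Borel function in one of the domain spaces of Theorem A or B, with $p<\infty$. Write $f=\sum_mh_m$ almost everywhere, with $h_m\in\mathcal D$ and $\sum_m\|h_m\|\le2\|f\|$. The estimates for rational radii give $\sum_mS^*h_m<\infty$ almost everywhere. Since null sets are negligible, for almost every $z$ the integrals $S_tf(z)$ converge absolutely for all $t$, and
$$S_tf(z)=\sum_mS_th_m(z)\quad\text{uniformly in }t.$$
So $S_tf(z)$ is continuous in $t$, and the same applies to $|f|$. All suprema over rational radii therefore equal the suprema over real radii.

Finally, $S_tf\to\Pi f$ almost everywhere for bounded $f$, by Step 3. Density and the maximal inequality extend this to every $f$ in Theorem B(2). The proofs of Theorems A and B are complete. ∎

### Sharpness

**The exponent and the Lorentz index.** We use Stein's example. For small $r_0$, let
$$h(r)=r^{1-n}\big(\log(1/r)\big)^{-1}1_{(0,r_0)}(r).$$
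The function $h(d(o,\cdot))$ belongs to $L^{p_n,q}(X)$ for every $q>1$, and to $L^p(X)$ for $1\le p\le p_n$. Its mean over any sphere through $o$ is infinite, because $\int_0^{r_0}dr/(r\log(1/r))=\infty$. So its maximal function is infinite at every $x\ne o$.

Now let $\Gamma\subset G$ be any lattice and $Z=\Gamma\backslash G$. Choose $2r_0$ smaller than the separation of the orbit $\Gamma o$, and put
$$f(\Gamma g)=\sum_{y\in\Gamma o}h(d(y,go)).$$
Then $f$ lies in the same Lebesgue and Lorentz spaces on $Z$. But $S_tf(\Gamma g)=\infty$ whenever $t=d(y,go)>0$ with $y\in\Gamma o$, and these radii are unbounded. Thus pointwise convergence fails at every point.

**The rate in (1).** The function $S_k1_{B_1}$ has integral $V(1)$ and is supported in $B_{k+1}$. By Hölder's inequality and (2),
$$\|S_k\|_{p\to p}\ge cV(k+1)^{-1/p'}\ge ck^{-n}e^{-2|\rho|k/p'}.$$
Since $S_k$ is self-adjoint, the same lower bound holds with $p$ in place of $p'$.

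## References

[B1] J. Bourgain, Estimations de certaines fonctions maximales, *C. R. Acad. Sci. Paris* 301 (1985), 499–502.

[B2] J. Bourgain, Averages in the plane over convex curves and maximal operators, *J. Analyse Math.* 47 (1986), 69–85.

[C] M. Cowling, Sur les coefficients des représentations unitaires des groupes de Lie simples, *Lecture Notes in Math.* 739 (1979), 132–178.

[CHH] M. Cowling, U. Haagerup, R. Howe, Almost $L^2$ matrix coefficients, *J. Reine Angew. Math.* 387 (1988), 97–110.

[CN] M. Cowling, A. Nevo, Uniform estimates for spherical functions on complex semisimple Lie groups, *Geom. Funct. Anal.* 11 (2001), 900–932.

[DP] S. Dakshi, S. Pusti, Spherical and lacunary maximal operators on rank one Riemannian symmetric spaces of noncompact type, arXiv:2609.15514.

[E] A. El Kohen, Maximal operators on hyperboloids, *J. Operator Theory* 3 (1980), 41–56.

[GV] R. Gangolli, V. S. Varadarajan, *Harmonic Analysis of Spherical Functions on Real Reductive Groups*, Springer, 1988.

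[H] S. Helgason, *Groups and Geometric Analysis*, Academic Press, 1984.

[HR] G. Hong, S. K. Ray, Noncommutative ergodic theorems for action of semisimple Lie groups, arXiv:2508.07444.

[I] A. D. Ionescu, Fourier integral operators on noncompact symmetric spaces of real rank one, *J. Funct. Anal.* 174 (2000), 274–300.

[J] R. L. Jones, Ergodic averages on spheres, *J. Analyse Math.* 61 (1993), 29–45.

[L] M. Lacey, Ergodic averages on circles, *J. Analyse Math.* 67 (1995), 199–206.

[MNS] G. A. Margulis, A. Nevo, E. M. Stein, Analogs of Wiener's ergodic theorems for semisimple Lie groups II, *Duke Math. J.* 103 (2000), 233–259.

[MSS] G. Mockenhaupt, A. Seeger, C. D. Sogge, Wave front sets, local smoothing and Bourgain's circular maximal theorem, *Ann. of Math.* 136 (1992), 207–218.

[N1] A. Nevo, Pointwise ergodic theorems for radial averages on simple Lie groups I, II, *Duke Math. J.* 76 (1994), 113–140; 86 (1997), 239–259.

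[N2] A. Nevo, Pointwise ergodic theorems for actions of groups, *Handbook of Dynamical Systems* 1B, Elsevier, 2006; arXiv:math/0601222.

[NS] A. Nevo, E. M. Stein, Analogs of Wiener's ergodic theorems for semisimple groups I, *Ann. of Math.* 145 (1997), 565–595.

[SS] C. D. Sogge, E. M. Stein, Averages over hypersurfaces: smoothness of generalized Radon transforms, *J. Analyse Math.* 54 (1990), 165–188.

[St] E. M. Stein, Maximal functions: spherical means, *Proc. Natl. Acad. Sci. USA* 73 (1976), 2174–2175.

[WYZ] Y. Wang, L. Yan, H.-W. Zhang, Growth estimates for solutions to the wave equation on Damek–Ricci spaces, arXiv preprint, November 2025.
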